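# Free splitting and free factor complexes are uniformly hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free splitting complex of any group, relative to any nonfull free factor system, is δ-hyperbolic for a single absolute constant δ. The same holds for all nonexceptional complexes of relative free factor systems. In particular, the sphere graph and the free factor graph of $F_n$ are hyperbolic with constants independent of $n$.

## 1. Introduction

Let $\Gamma$ be a freely decomposable group. Let $\mathcal A=\{[A_1],\dots,[A_m]\}\ne\{[\Gamma]\}$ be a free factor system, so that $\Gamma=A_1*\dots*A_m*F_r$ with each $A_i$ nontrivial and $r$ finite.

A *free splitting rel $\mathcal A$* is a minimal action of $\Gamma$ on a simplicial tree, not a point, with trivial edge stabilizers and finitely many edge orbits, in which each $A_i$ fixes a vertex. We consider two graphs with edges of length one, the 1-skeleta of the complexes of [HM2].

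- The vertices of $\mathcal{FS}(\Gamma;\mathcal A)$ are the free splittings rel $\mathcal A$, up to equivariant homeomorphism. Two are adjacent if one collapses to the other.
- The vertices of $\mathcal{FF}(\Gamma;\mathcal A)$ are the free factor systems $\mathcal B\sqsupset\mathcal A$ other than $\mathcal A$ and $\{[\Gamma]\}$, where $\sqsubset$ is containment up to conjugacy. Two are adjacent if one contains the other.

The system $\mathcal A$ is *nonexceptional* if its *depth* $2r+m-1$ is at least $3$. A connected graph is *δ-hyperbolic* if, in every geodesic triangle with corners at vertices, each vertex of one side is within δ of the union of the other two sides.

### Previous results

Handel and Mosher proved that $\mathcal{FS}(F_n)$ is hyperbolic [HM1]; other proofs are in [HH, BF2]. Bestvina and Feighn proved that the free factor graph of $F_n$ is hyperbolic [BF1]; see also [KR]. Handel and Mosher extended both theorems to $\mathcal{FS}(\Gamma;\mathcal A)$ and $\mathcal{FF}(\Gamma;\mathcal A)$ in [HM2]; see also Horbez [Ho]. Their constants depend on $r$ and $m$, as they do in the 2026 overview [HM3].

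Curve graphs and arc graphs are known to be hyperbolic with constants independent of the surface [Ao, Bo, CRS, HPW]. For the sphere graph $\mathcal{FS}(F_n)$, Clay, Qing and Rafi proved that surgery paths with the same endpoints fellow travel with a rank-independent constant [CQR]. They note that this does not give uniform hyperbolicity, which they call "a central open question" in the study of $\mathrm{Out}(F_n)$.

### New results

We answer that question, in the full generality of [HM2].

**Theorem A.** For every $\Gamma$ and $\mathcal A$, the graph $\mathcal{FS}(\Gamma;\mathcal A)$ is connected and δ-hyperbolic with $\delta=2\cdot10^7$.

**Theorem B.** Let $Y\subset\mathcal{FS}(\Gamma;\mathcal A)$ be the set of splittings in which every member of a given family of subgroups fixes a vertex. Every geodesic with endpoints in $Y$ stays within $Q=2\cdot 10^6$ of $Y$.

**Theorem C.** There is an absolute constant $\delta'$ such that $\mathcal{FF}(\Gamma;\mathcal A)$ is connected and $\delta'$-hyperbolic for every $\Gamma$ and every nonexceptional $\mathcal A$. The same holds for the free factor graphs of all $F_n$, $n\ge3$.

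We have not tried to optimize the constants.

### Method

In [HM1, HM2], a path is transported along a fold sequence and shortened one step at a time. The rank enters through a pigeonhole argument: one waits until a subgraph has more component orbits than a splitting can have natural vertex orbits.

We keep the step-by-step strategy and replace this count by an extremal argument. We use a combinatorial form of Hatcher's sphere surgery [Ha] and retain only the outermost pieces of a sphere. These give analogues of the unicorn arcs of [HPW], which we describe as corners of cuts, in the manner of Stallings and Dunwoody.

The main step is Proposition 4.3. If two spheres are at distance at most $N$, and surgery moves one of them a distance of order $N\log N$, then their surgeries contain spheres with fewer than $N$ crossings. Those spheres are at distance $O(\log N)$.

Apart from elementary Bass–Serre theory, we use two outside results: Dunwoody's construction of a tree from a nested family and, for Theorem C only, a criterion of Kapovich and Rafi. Both are stated where they are used. The symbol $\subset$ allows equality.

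## 2. Free splittings as families of cuts

A *half-tree* is the vertex set of a component of a tree minus an open edge. We use two standard facts.

**(T1)** If edge stabilizers are trivial, then a nontrivial element fixes at most one vertex, and a subgroup consisting of elliptic elements fixes a vertex.

**(T2)** Every edge of a free splitting lies on an axis. Hence every half-tree $Z$ satisfies $gZ\subsetneq Z$ for some $g$, and $Z$ contains infinitely many vertices of every orbit.

Fix a free splitting $T_0$ whose nontrivial vertex stabilizers are exactly the conjugates of the $A_i$. Call a vertex of $T_0$ *special* if its stabilizer is nontrivial. Let $\Omega$ be the set consisting of the ends of $T_0$ and the special vertices.

Let $Y$ be a set of vertices of $T_0$ with finite coboundary, meaning that only finitely many edges join $Y$ to its complement. Let $\widehat Y\subset\Omega$ consist of the special vertices in $Y$ and the ends of rays in $Y$. The map $Y\mapsto\widehat Y$ is equivariant and respects Boolean operations. If $Y$ is infinite then $\widehat Y\neq\emptyset$. This follows from König's lemma, since nonspecial vertices have finite valence.

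A *cut* is a set $h=\widehat Y$ other than $\emptyset$ and $\Omega$. Its *sides* are $h$ and $h^*=\Omega\setminus h$. We say that $h$ is *constant* on a set if that set is contained in a side of $h$.

Two cuts *cross* if each side of one meets each side of the other. Otherwise they are *nested*. Thus $h$ and $k$ are nested exactly when $h$ is constant on a side of $k$.

**Lemma 2.1.** Let $h,k,l$ be cuts.

(a) The cut $gl$ crosses $h$ for only finitely many $g\in\Gamma$.

(b) Only finitely many cuts of the form $gl$ satisfy $h\subset gl\subset k$.

*Proof.* Choose a finite subtree $P\subset T_0$ containing the coboundaries of vertex sets that define $h$ and $k$. Choose $P'$ similarly for $l$. Since edge stabilizers are trivial, $P$ and $gP'$ share no edge for all but finitely many $g$.

For such $g$, let $X$ be the vertex set of the component containing $gP'$ after the edges of $P$ are removed. Let $X'$ be the vertex set of the component containing $P$ after the edges of $gP'$ are removed. Every vertex lies in $X\cup X'$.

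The cuts $h$ and $k$ are constant on $\widehat X$. The cut $gl$ is constant on $\widehat{X'}$, so one of its sides is contained in $\widehat X$. This proves (a).

Suppose also that $h\subset gl\subset k$. If $gl\subset\widehat X$, then $h=\widehat X=gl$. If $gl^*\subset\widehat X$, then $k^*=\widehat X=gl^*$. This proves (b). ∎

A *sphere* is a cut that has trivial stabilizer and is nested with all its translates. No element $g$ exchanges the sides of a sphere: it would have order two, so it would fix a special vertex, which is a point of $\Omega$.

For a sphere $a$, put $[a]=\Gamma a\cup\Gamma a^*$. Spheres $a,b$ are *compatible* if every translate of $a$ is nested with $b$. Let $\mathcal G$ be the graph whose vertices are the classes $[a]$, with distinct compatible classes adjacent. Write $d(a,b)$ for the distance from $[a]$ to $[b]$ in $\mathcal G$.

The following dictionary is standard. We include a proof covering arbitrary groups $A_i$.

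**Proposition 2.2.** Free splittings rel $\mathcal A$ correspond bijectively to finite nonempty cliques of $\mathcal G$, and collapsing corresponds to passing to a subclique. If $\Sigma(T)$ is the union of the classes in the clique of $T$, then $\Sigma(T)$ is equivariantly isomorphic, as a poset with complementation, to the set of half-trees of $T$.

Here $T$ has its natural simplicial structure, in which vertices of valence two have nontrivial stabilizer.

*Proof.* Given $T$, choose an equivariant map $f$ from the vertices of $T_0$ to those of $T$. For a half-tree $Z$ of $T$, the set $f^{-1}(Z)$ has finite coboundary, because $T_0$ has finitely many edge orbits and $T$ has trivial edge stabilizers. Put $h_Z=\widehat{f^{-1}(Z)}$. This is a cut by (T2). Changing $f$ changes $f^{-1}(Z)$ only by finitely many nonspecial vertices, so $h_Z$ does not depend on $f$.

The map $Z\mapsto h_Z$ preserves complements and inclusions. It also preserves strict inclusions. Indeed, if $Z\subsetneq Z'$, then $Z'\setminus Z$ contains either a half-tree or a vertex of valence two. The stabilizer of such a vertex has order two and fixes a special vertex of $T_0$, which $f$ maps to the given vertex. In both cases $h_{Z'}\setminus h_Z\ne\emptyset$.

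Since any two half-trees are nested, $Z\mapsto h_Z$ is an order embedding. Its image $\Sigma(T)$ therefore consists of spheres and defines a finite clique.

If $T$ collapses to $S$, composing $f$ with the collapse shows that $\Sigma(S)\subset\Sigma(T)$. Conversely, if $\Sigma(S)\subset\Sigma(T)$, then collapsing the other edges of $T$ gives $S$, because a tree is determined by its half-trees. It remains to realize every finite nonempty clique.

Let $\Sigma$ be the union of such a clique. Dunwoody's theorem [Du, Theorem 2.1] says that a family of pairwise nested, nonempty proper subsets, closed under complements and with finitely many members between any two, is canonically the poset of half-trees of a tree. It applies to $\Sigma$ by Lemma 2.1(b). We obtain a $\Gamma$-tree $T$ with half-trees $Z_h$ for $h\in\Sigma$. It has trivial edge stabilizers and finitely many edge orbits.

If $T$ were not minimal, some $Z_h$, and hence $h$, would be disjoint from its translates by all $g\ne1$. But $h$ contains either a special vertex or a set $\widehat W$ with $W$ a half-tree of $T_0$. The stabilizer of that vertex, or (T2), gives a contradiction.

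Choose vertex sets $Y_h$ with $\widehat{Y_h}=h$, equivariantly and compatibly with complements. Fix $h_0\in\Sigma$ and a vertex $v$ of $T_0$. Apply the proof of Lemma 2.1 with $v\in P$. It shows that, for all but finitely many $h\in\Sigma$, if $v\notin Y_h$ then $h$ is contained in a side of $h_0$. Consequently, for each vertex $t$ of $T$,
$$v\in Y_h\iff t\in Z_h\qquad\text{for all but finitely many }h\in\Sigma. \tag{1}$$

If $v$ is special, the half-trees $Z_h$ with $v\in h$ pairwise intersect. By (1) they have a common vertex $f(v)$. This vertex is unique, so the stabilizer of $v$ fixes it. Thus $T$ is a free splitting rel $\mathcal A$.

Extend $f$ equivariantly over the finitely many orbits of nonspecial vertices. By (1), the sets $f^{-1}(Z_h)$ and $Y_h$ differ by finitely many nonspecial vertices. Hence $\Sigma(T)=\Sigma$. ∎

## 3. Surgery

Fix a sphere $b$, the *target*, and a point $\omega\in\Omega$. The results of this section hold for every such choice.

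The elements of $[b]$ are called *half-spaces*, and the pairs $\bar H=\{H,H^*\}$ are called *walls*. The group acts freely and transitively on the walls. The *root* of the wall $g\bar b$ is $g\omega$.

Let $H$ be a half-space or $\Omega$. A wall is *inside* $H$ if one of its sides is a proper subset of $H$. No wall is inside both $L$ and $L^*$. Two further observations follow directly from the definitions.

**(O1)** If a subset of $H$ meets both sides of a wall, that wall is inside $H$.

**(O2)** If a cut $u$ crosses $L$ and $z\subset u$ is a cut, then $z$ either crosses $L$ or is contained in a side of $L$.

### Disks

A *disk* is a pair $E=(h,H)$, where $h$ is a sphere and one of the following holds:

- $H=\Omega$;
- $H$ is a half-space crossing $h$, and $h$ does not contain the root of $\bar H$.

The *cap* of $E$ is the cut $c(E)=h\cap H$. The *interior walls* of $E$ are the walls inside $H$ that cross $h$; there are finitely many. A *subdisk* of $E$ is a disk $(h',H')$ with $h'$ a side of $h$ and $H'\subset H$. We say that $E$ *lies in* a half-space $L$ if $H\subset L$ or $h$ is constant on $L^*$.

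In the 3-manifold picture, $E$ is the part of the sphere $h$ in the half-space $H$. Its cap is obtained by attaching the disk in the wall $\bar H$ that avoids the root. The proofs do not use this picture.

**Lemma 3.1.** Let $E=(h,H)$ be a disk.

(a) If $E$ lies in $L$, then every subdisk of $E$ lies in $L$, every interior wall of $E$ is inside $L$, and $c(E)$ is constant on $L^*$.

(b) If $\bar L$ is not interior to $E$, then $E$ lies in $L$ or in $L^*$.

In particular, $c(E)$ crosses only interior walls of $E$.

*Proof.* (a) The statement about subdisks is immediate. An interior wall has both of its sides met by $H$ and by each side of $h$. One of these three sets is contained in $L$, so (O1) applies.

The statement about $c(E)$ is clear if $H\subset L$, if $h\subset L$, or if $H=\Omega$. In the remaining case $L^*\subset h$. Then $L^*$ is contained in a side of $H$ by (O2), so $h\cap H$ is constant on it.

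(b) If $\bar L$ is not inside $H$, then $H$ is contained in a side of $L$ by (O1). If $L$ does not cross $h$, then $h$ is constant on a side of $L$. ∎

Say that $(h,H)$ *pierces* $(k,K)$ if $K\ne\Omega$, the wall $\bar K$ is interior to $(h,H)$, and a side of $h$ is contained in $k$.

**Lemma 3.2.** Let $(h,H)$ and $(k,K)$ be disks with $h,k$ nested. If neither pierces the other, their caps $x$ and $y$ are nested. If moreover $H,K$ are half-spaces with $K^*\subsetneq H$, then $x\neq y$.

*Proof.* If $H\cap K=\emptyset$ or $H=K=\Omega$, there is nothing to prove. If $H=K\neq\Omega$, then $h\cup k$ misses the root. So $h$ and $k$ are disjoint or comparable, and the same holds for $x$ and $y$. Up to symmetry, two cases remain.

*Case $K\subsetneq H$.* If $h$ is constant on $k$, then $y$ is contained in $x$ or disjoint from it. Otherwise a side $z$ of $h$ is contained in $k$. As there is no piercing, $z$ does not cross $K$. By (O2), either $z\subset K^*$ or $z\subset K$.

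If $z\subset K^*$, then $h$ is constant on $K$, and again $y$ is contained in $x$ or disjoint from it. If $z\subset K\subset H$, then $H=\Omega$, since otherwise $h$ would cross $H$. Then $z$ is a side of $x=h$ and $z\subset y$.

*Case $K^*\subsetneq H$, with $H,K$ half-spaces.* A side of $h$ contained in $k$ does not cross $K$, and it meets $H^*\subset K$. By (O2) it is contained in $K$, hence in $y$. Symmetrically, a side of $k$ contained in $h$ is contained in $x$. There are now four possibilities.

- If $h\cap k=\emptyset$, then $x\cap y=\emptyset$.
- If $h\subset k$, then $x\subsetneq h\subset y$.
- If $k\subset h$, then $y\subsetneq k\subset x$.
- If $h\cup k=\Omega$, then $h^*\subset y$ and $k^*\subset H$. The latter gives $H^*\subset k\cap K=y$. So $x^*=h^*\cup H^*\subset y$.

In each case $x$ and $y$ are nested and distinct. ∎

### Stages and leaves

A *stage* is a set $I$ of cuts, each crossing $b$ and missing $\omega$, with the following property: every cut that crosses $b$ and is contained in a member of $I$ belongs to $I$. Unions of stages are stages. We write $\langle U\rangle$ for the smallest stage containing a set $U$ of cuts that cross $b$ and miss $\omega$.

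A cut $u$ is *$I$-small* at the wall $g\bar b$ if $g^{-1}u\in I$. A wall is *$I$-marked* for $h$ if a side of $h$ is $I$-small at it.

A disk $(h,H)$ is an *$I$-leaf* if both of the following hold:

- either $H=\Omega$ or $h$ is $I$-small at $\bar H$;
- no interior wall is $I$-marked for $h$.

It is a leaf *of $a$* if $h\in[a]$. Translates of $I$-leaves are $I$-leaves. The $I$-leaves of $a$ depend only on the finite set $I\cap[a]$.

**Lemma 3.3.**

(a) If $I\subset J$, every $I$-leaf has a subdisk that is a $J$-leaf. In particular every sphere has a $J$-leaf.

(b) If $(h,H)$ and $(k,K)$ are $I$-leaves and $h,k$ are nested, then their caps are nested.

(c) The cap of an $I$-leaf is a sphere.

*Proof.* (a) Suppose the $I$-leaf $(h,H)$ is not a $J$-leaf. Take a minimal half-space $H'\subsetneq H$ whose wall is $J$-marked for $h$, and let $h'$ be the side of $h$ that is small there. Then $(h',H')$ is a $J$-leaf. For the last assertion, start from the $\emptyset$-leaf $(h,\Omega)$.

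(b) If $(h,H)$ pierced $(k,K)$, then $\bar K$ would be an $I$-marked interior wall of $(h,H)$. So neither leaf pierces the other, and Lemma 3.2 applies.

(c) By (b), the cap $x=h\cap H$ is nested with its translates. We may assume $H\ne\Omega$. Suppose $gx=x$ with $g\ne1$. Then $gH$ and $H$ are distinct and intersect. If they are comparable, we may assume $gH\subsetneq H$. Then $x\subset g^nH\subset H$ for all $n\ge0$, contradicting Lemma 2.1(b). Otherwise $gH^*\subsetneq H$, which contradicts the last assertion of Lemma 3.2. ∎

Let $\Phi_I(a)\subset\mathcal G$ be the set of classes of caps of $I$-leaves of $a$. It is a nonempty clique, and $\Phi_\emptyset(a)=\{[a]\}$ and $\Phi_I(b)=\{[b]\}$. Applying Lemma 3.3(b) along a path gives
$$d(x,x')\le\max\{1,d(a,a')\}\qquad\text{for all }x\in\Phi_I(a),\ x'\in\Phi_I(a'). \tag{2}$$

**Lemma 3.4.** Suppose $I\subset J$ and $(J\setminus I)\cap[a]$ has exactly one element. Let $E$ be an $I$-leaf of $a$, and let $E'$ be a subdisk of $E$ that is a $J$-leaf. Then $c(E)$ and $c(E')$ are compatible.

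*Proof.* Write $E=(h,H)$ and $E'=(h',H')$. We may assume $H'\subsetneq H$. Since $\Gamma$ acts freely on the pairs $\{gh,gh^*\}$, exactly one wall is $J$-marked but not $I$-marked for $h$. So $\bar H'$ is the only $J$-marked interior wall of $E$.

The cap $c(E')$ is contained in $c(E)$ or disjoint from it. Now let $g\ne1$. If $E$ pierced $gE'$, then $g\bar H'$ would be a second $J$-marked interior wall of $E$. If $gE'$ pierced $E$, then $\bar H$ would be an $I$-marked interior wall of $gE'$, hence of $gE$. Both are impossible, so Lemma 3.2 applies. ∎

Given $I\subset J$, list $(J\setminus I)\cap[a]$ as $u_1,u_2,\dots$, with subsets before supersets. Each stage $I\cup\langle u_1,\dots,u_i\rangle$ contains exactly one more element of $[a]$ than the previous one. The last has the same leaves of $a$ as $J$. Lemma 3.4 therefore has two consequences.

**Intermediate values.** Put $\rho_a(I)=d(a,\Phi_I(a))$. This increases by at most one at each step. So for each integer $t$ with $\rho_a(I)\le t\le\rho_a(J)$, there is a stage $I'$ with $I\subset I'\subset J$ and $\rho_a(I')=t$.

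**Surgery paths.** Take $I=\emptyset$, and let $J$ consist of all cuts that cross $b$ and miss $\omega$. A $J$-leaf has no interior walls, so its cap is compatible with $b$ by Lemma 3.1. We obtain a path from $[a]$ to $[b]$ in $\mathcal G$ whose vertices, apart from $[b]$, lie in $\bigcup_{I'}\Phi_{I'}(a)$. We call it a *surgery path*. In particular $\mathcal G$ is connected.

Let $i(a,b)$ be the number of $g\in\Gamma$ such that $ga$ crosses $b$. This is also the number of walls that cross $a$. The usual halving argument gives the following bound.

**Lemma 3.5.** For all spheres $a,b$ we have $d(a,b)\le1+\log_2(i(a,b)+1)$.

*Proof.* Induct on $i=i(a,b)$. The case $i=0$ is clear. Otherwise choose $h\in[a]$ minimal among the elements of $[a]$ that cross $b$. Take $\omega\notin h$ and $I=\langle h\rangle$, so that $I\cap[a]=\{h\}$.

Both $(h,b)$ and $(h,b^*)$ are $I$-leaves, and their caps are compatible with $a$ by Lemma 3.4. Their sets of interior walls partition the $i-1$ walls other than $\bar b$ that cross $h$. By Lemma 3.1, one of the caps $x$ satisfies $i(x,b)+1\le(i+1)/2$. Apply the induction hypothesis to $x$. ∎

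## 4. Uniform contraction

We keep the target $b$ and the point $\omega$. Disks $E=(h,H)$ and $F=(k,K)$ *meet* if $h$ crosses $k$ and there is no half-space $L$ such that $E$ lies in $L$ and $F$ lies in $L^*$. Put
$$\mu(E,F)=\#\{g\in\Gamma: gE\text{ meets }F\}.$$

When $H,K\neq\Omega$, call the pair $(E,F)$ *closed* if $h$ crosses $k$, a side of $h$ is contained in $K$, and a side of $k$ is contained in $H$. The picture is that the two disks intersect in a whole circle.

**Lemma 4.1.** Let $E=(h,H)$ and $F=(k,K)$ be disks.

(a) If $h$ crosses $k$ and the disks have a common interior wall, they meet.

(b) If $E'$ and $F'$ are subdisks of $E$ and $F$ that are leaves for the same stage, then
$$d(c(E'),c(F'))\le1+\log_2(\mu(E,F)+1).$$

(c) Suppose $H,K\ne\Omega$ and $E$ meets $F$. Then $\bar H=\bar K$, or $\bar H$ is interior to $F$, or $\bar K$ is interior to $E$, or $(E,F)$ is closed.

*Proof.* (a) This follows from Lemma 3.1(a), since no wall is inside both $L$ and $L^*$.

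(b) Suppose $gE$ does not meet $F$. If $gh$ and $k$ are nested, so are $gc(E')$ and $c(F')$, by Lemma 3.3(b). Otherwise, by Lemma 3.1(a), these caps are constant on $L^*$ and on $L$ respectively, for some $L$. They then have disjoint sides, so again they are nested. Hence $i(c(E'),c(F'))\le\mu(E,F)$, and Lemma 3.5 applies.

(c) Suppose the first three alternatives fail. By Lemma 3.1(b), $F$ lies in $H$ or in $H^*$. Since $E$ lies in $H$ and meets $F$, the disk $F$ lies in $H$. Similarly $E$ lies in $K$.

If $K\subsetneq H$, then $h$ must be constant on $K^*\supset H^*$, although $h$ crosses $H$. Likewise $H\subsetneq K$ is impossible. So $k$ is constant on $H^*$ and $h$ is constant on $K^*$, which means that $(E,F)$ is closed. ∎

The next lemma shows that a closed pair occurs only when the surgery has not moved far.

**Lemma 4.2.** Let $E=(h,H)$ and $F=(k,K)$ be $I$-leaves with $H,K\ne\Omega$. Assume:

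$(\ast)$ there is no $g$ such that $gh$ crosses $k$ and $g\bar H$ is interior to $F$.

If $(gE,F)$ is closed for some $g$, then $d(h,c(E))\le d(h,k)+1$.

*Proof.* Among the finitely many closed pairs $(gE,F)$, choose one for which the side of $gh$ contained in $K$ is minimal. Replacing $E$ by a translate, assume that this pair is $(E,F)$. Let $h'\subset K$ and $k'\subset H$ be the corresponding sides of $h$ and $k$, and put
$$q=h'\cap k'\subset H\cap K.$$

*Step 1: $q$ is a sphere and $d(h,q)\le d(h,k)$.*

For this step only, apply Section 3 with target $h'$, a root outside $k'$, and the stage $\langle k'\rangle$. We claim that $(k',h')$ is a leaf.

A marked interior wall would give an element $g$ such that $gh$ crosses $k$, a side of $gh$ is properly contained in $h'\subset K$, and a side of $k$ is contained in $gk'\subset gH$. Then $(gE,F)$ would be closed, contradicting minimality.

So the cap $q$ is a sphere by Lemma 3.3(c). Apply (2) to $k$ and the target $h'$. Since $h$ crosses $k$, we have $d(h,k)\ge1$, so $d(q,h)\le d(k,h)$.

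*Step 2: $q$ is compatible with $c(E)$.*

Return to the target $b$ and the stage $I$. Fix $g$ and write $u=gh$, $L=gH$ and $y=u\cap L=gc(E)$. Suppose that $y$ crosses $q$. Since $u$ is $I$-small at $\bar L$ and $E,F$ are $I$-leaves, (O2) gives:

$(\dagger)$ If $\bar L$ is inside $H$, every side of $h$ contained in $u$ is contained in a side of $L$. The same holds with $K,k$ in place of $H,h$.

First suppose that $u$ is constant on some $z\in\{h',k'\}$. As $y$ intersects $q$, we have $q\subset z\subset u$. Since $y$ crosses $q$, the set $q$ meets both sides of $L$. By (O1), $\bar L$ is inside both $H$ and $K$. But $z$ meets both sides of $L$, contradicting $(\dagger)$.

So $u$ is constant on neither $h'$ nor $k'$. In particular $g\ne1$. Since $u$ is nested with $h$, it has a side $u'\subsetneq h'$. There are two cases.

*Case 1: $u$ is nested with $k$.* A side of $u$ is contained in $k'$. This side is $u'$, because $h'\cup k'\ne\Omega$. Thus $u'\subset q$. As $y\not\subset q$, we have $u'=u^*$.

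Now $u^*\subset H\cap K$ meets both sides of $L$, so $\bar L$ is inside both $H$ and $K$. The sets $h'^*$ and $k'^*$ are contained in $u$. By $(\dagger)$, each is contained in a side of $L$. They intersect, so it is the same side. Hence $y=u\cap L$ is constant on $q^*=h'^*\cup k'^*$, a contradiction.

*Case 2: $u$ crosses $k$.* Since $u'\subset K$, the wall $\bar L$ is inside $K$ by (O1). By $(\ast)$, $k$ does not cross $L$. If $k$ were constant on $L^*$, then $(gE,F)$ would be closed, contradicting minimality. So $k$ is constant on $L$. As $y$ intersects $q$, we get $L\subset k'\subset H$. Since $g\neq1$, the wall $\bar L$ is inside $H$.

If $u'=u$, then $y\subset h'\cap k'=q$. If $u'=u^*$, then $h'^*\subset u$. The set $h'^*$ intersects $k'^*\subset L^*$, so $(\dagger)$ gives $h'^*\subset L^*$. Then $y\subset L\subset h'\cap k'=q$. Both conclusions contradict the assumption that $y$ crosses $q$.

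Steps 1 and 2 together prove the lemma. ∎

**Proposition 4.3.** Let $N\ge2$ be a power of two. Put $\ell=1+\log_2N$ and $R=N(4\ell+6)$. Let $J$ be a stage, and let $a,a'$ be spheres with
$$d(a,a')\le N\qquad\text{and}\qquad d(a,\Phi_J(a))\ge R.$$
Then $d(x,x')\le\ell+2$ for all $x\in\Phi_J(a)$ and $x'\in\Phi_J(a')$.

*Proof.* Choose spheres $a=a_0,a_1,\dots,a_N=a'$ with consecutive terms compatible, allowing repetitions. Write $\rho=\rho_a$. In distances, a leaf stands for its cap.

For $j=1,\dots,N$ we construct a stage $I_j\subset J$, an $I_j$-leaf $E_j$ of $a$, and an $I_j$-leaf $F_j$ of $a_j$, such that
$$\mu(E_j,F_j)\le j-1,\qquad N+1\le\rho(I_j)\le N+1+(j-1)(4\ell+5). \tag{3}$$

This suffices. By Lemmas 3.3(a) and 4.1(b), the disks $E_N$ and $F_N$ have subdisks that are $J$-leaves at distance at most $\ell$, and both $\Phi_J(a)$ and $\Phi_J(a')$ are cliques.

For $j=1$, choose $I_1\subset J$ with $\rho(I_1)=N+1$, and take any leaves. Since $a$ and $a_1$ are compatible, $\mu(E_1,F_1)=0$.

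Now let $j<N$. Write $I,E,F$ for $I_j,E_j,F_j$, and put $t=\rho(I)$. Let $f\in[a_j]$ be the first entry of $F$.

*Step 1: the new stage.*

By (3), $t+2\ell+4\le R$. So there is a stage $I'$ with
$$I\subset I'\subset J,\qquad \rho(I')=t+2\ell+4.$$
Let $U$ be the set of members of $I'$ of the form $g^{-1}f$ or $g^{-1}f^*$, where $g\bar b$ is interior to $F$. Put
$$I''=I\cup\langle U\rangle\subset I'.$$
By equivariance, this stage has the following property.

**(S)** If $u$ is $I''$-small but not $I$-small at a wall $\bar L$, then there are $g\in\Gamma$ and a side $s$ of $gf$ such that $u\subset s$, the cut $s$ is $I''$-small at $\bar L$, and $\bar L$ is interior to $gF$.

We use (S) together with the following observation.

**(S′)** In the situation of (S), let $z$ be a cut that crosses both $u$ and $L$ and is nested with $s$. Then $\bar L$ is $I''$-marked for $z$.

Indeed, both sides of $z$ intersect $u\subset s$. So nestedness forces one side of $z$ to be contained in $s$.

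*Step 2: the new leaves.*

Use Lemma 3.3(a) to choose:

- $I'$-leaves $E'$ and $F'$ that are subdisks of $E$ and $F$;
- an $I''$-leaf $E''=(h,H)$ that is a subdisk of $E$;
- an $I$-leaf $G$ of $a_{j+1}$, and an $I''$-leaf $G''=(k,K)$ that is a subdisk of $G$.

By the definition of $U$, the disk $F'$ is also an $I''$-leaf. Lemma 4.1(b) therefore gives
$$d(E,F)\le\ell,\qquad d(E',F')\le\ell,\qquad d(E'',F')\le\ell.$$
Also $d(a,E)\le t+1$ and $t+2\ell+4\le d(a,E')\le t+2\ell+5$. Hence
$$t+4\le d(a,E'')\le t+4\ell+5. \tag{4}$$
So $I_{j+1}=I''$ satisfies the bounds on $\rho$ in (3), and $d(E,E'')>0$.

Next, $d(E,E')\ge2\ell+3$, so $d(F,F')\ge3$. By (2), $d(F,G)\le1$ and $d(F',G'')\le1$. Hence $d(G,G'')>0$.

It follows that $H$ and $K$ are half-spaces, that $\bar H$ is interior to $E$, and that $\bar K$ is interior to $G$. Since $E$ and $G$ are $I$-leaves, (S) applies to $h$ at $\bar H$, to $k$ at $\bar K$, and to their translates.

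*Step 3: $\mu(E'',G'')\le j$.*

We consider the four alternatives of Lemma 4.1(c) for an element $g$ such that $gE''$ meets $G''$.

(i) *The wall $g\bar H$ is interior to $G''$.* This is impossible whenever $gh$ crosses $k$. Indeed, $k$ is nested with every element of $[a_j]$. So (S′), with $u=gh$ and $z=k$, would make $g\bar H$ an $I''$-marked interior wall of $G''$. In particular the pair $E'',G''$ satisfies $(\ast)$.

(ii) *The pair $(gE'',G'')$ is closed.* Lemma 4.2 then gives
$$d(a,E'')\le d(a,a_{j+1})+1\le N+1\le t,$$
contradicting (4).

(iii) *The walls $g\bar H$ and $\bar K$ are equal.* This holds for only one $g$.

(iv) *The wall $\bar K$ is interior to $gE''$.* Apply (S) once to $k$ at $\bar K$. This gives $g_0$, independent of $g$, and a side $s\supset k$ of $g_0f$, with $\bar K$ interior to $g_0F$.

The cut $gh$ crosses both $k$ and $K$. The wall $\bar K$ is not $I''$-marked for $gh$, because $gE''$ is an $I''$-leaf. By (S′), $gh$ crosses $g_0f$. Moreover $\bar K$ is interior to both $gE$ and $g_0F$. By Lemma 4.1(a), $g_0^{-1}gE$ meets $F$. So there are at most $\mu(E,F)\le j-1$ such elements $g$.

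Altogether $\mu(E'',G'')\le j$. Taking $E_{j+1}=E''$ and $F_{j+1}=G''$ completes the induction. ∎

**Corollary 4.4.** Let $p$ be any path of length $n$ from $[a]$ to $[b]$ in $\mathcal G$. Every vertex $x$ of a surgery path from $[a]$ to $[b]$ satisfies
$$d(x,p)\le\frac{15\,n}{4096}+237583.$$

*Proof.* Take $N=4096$, so that $\ell=13$ and $R=237568$. We may assume $x\in\Phi_J(a)$ for some stage $J$. Choose vertices $p_0=[a],p_1,\dots,p_M=[b]$ on $p$, with $M=\lceil n/N\rceil$ and $d(p_i,p_{i+1})\le N$. Choose $x_i\in\Phi_J(p_i)$ with $x_0=x$.

Since $x_M=p_M$, there is a least $i$ with $d(p_i,x_i)\le R$. For $j<i$ we have $d(p_j,\Phi_J(p_j))\ge R$, so Proposition 4.3 gives $d(x_j,x_{j+1})\le15$. Hence $d(x,p_i)\le15M+R$. ∎

## 5. Proofs of Theorems A and B

Put $\varepsilon=1/120$ and $C=5\cdot10^5$. Call a path $\sigma$ in a graph *taut* if, for every path $p$ with the same endpoints, each vertex of $\sigma$ is within $\varepsilon|p|+C$ of $p$. Here $|p|$ is the length of $p$.

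The next lemma is a variant of the usual proof of stability of quasigeodesics [BH, III.H.1.7].

**Lemma 5.1.** Let $X$ be a connected graph.

(a) If any two vertices are joined by a taut path, then $X$ is $(24C+10)$-hyperbolic.

(b) If any two vertices of a set $Y$ are joined by a taut path with vertices in $Y$, then every vertex of a geodesic with endpoints in $Y$ is within $3C$ of $Y$.

*Proof.* We use the following observation three times. Suppose two paths have the same endpoints, the first lies within $\kappa$ of the second, and $z$ is a vertex of the second. Then the first has equal or adjacent vertices that are within $\kappa$ of the part of the second up to $z$ and of the part from $z$ on, respectively.

(a) Let $z$ be a vertex of a geodesic $\gamma$, and let $p$ be a path with the same endpoints. A taut path between these endpoints lies within $\kappa=\varepsilon|p|+C$ of both $\gamma$ and $p$. By the observation, $z$ lies on a subsegment of $\gamma$ of length at most $2\kappa+1$ whose ends are within $\kappa$ of the taut path. Therefore
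$$d(z,p)\le3\varepsilon|p|+3C+1. \tag{5}$$

Suppose now that every subpath of $p$ has length at most three times the distance between its ends. Choose $z\in\gamma$ maximizing $D=d(z,p)$. Let $z_1,z_2\in\gamma$ lie at distance $2D$ on either side of $z$, taking an endpoint of $\gamma$ if it is nearer. Let $y_i\in p$ be nearest to $z_i$. Then $d(y_1,y_2)\le6D$.

Travel from $z_1$ to $y_1$ along a geodesic, then along $p$ to $y_2$, then along a geodesic to $z_2$. This path has length at most $20D$ and stays at distance at least $D$ from $z$. By (5), $D\le D/2+3C+1$, so $D\le6C+2$.

By the observation, each vertex of $p$ lies on a subpath of length at most $3(2D+1)$ whose ends are within $D$ of $\gamma$. So $p$ lies within $4D+2\le24C+10$ of $\gamma$.

Finally, given a geodesic triangle with corners $u,v,w$, let $w'$ be a vertex of $[u,v]$ nearest to $w$. For $s\in[u,w']$ and $t\in[w',w]$ we have $d(t,w')\le d(s,t)$, so $d(s,w')+d(w',t)\le3d(s,t)$. The preceding paragraphs thus apply to $p=[u,w']\cup[w',w]$. Hence $[u,w']$ lies within $24C+10$ of $[u,w]$. Likewise $[w',v]$ lies within $24C+10$ of $[v,w]$.

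(b) Let $\gamma$ be a geodesic with endpoints in $Y$, and choose $z\in\gamma$ maximizing $D=d(z,Y)$. Choose $z_1,z_2$ as above, and let $y_i\in Y$ be nearest to $z_i$. The path
$$p=[y_1,z_1]\cup[z_1,z_2]\cup[z_2,y_2]$$
has length at most $6D$, where the middle segment follows $\gamma$. A taut path in $Y$ from $y_1$ to $y_2$ lies within $\kappa=6\varepsilon D+C$ of $p$.

By the observation, there are vertices $t_1,t_2$ of $p$, on either side of $z$, that are within $\kappa$ of $Y$ and satisfy $d(t_1,t_2)\le2\kappa+1$. If both lie on $[z_1,z_2]$, then $D\le2\kappa+1$.

Otherwise one of them lies on a nondegenerate segment $[y_i,z_i]$. Any such segment has length at most $D$ and satisfies $d(z_i,z)=2D$. The triangle inequality gives $d(t_1,t_2)\ge D$, so again $D\le2\kappa+1$.

Thus $D\le D/10+2C+1$, and so $D\le3C$. ∎

**Proof of Theorem A.** By Proposition 2.2, we may regard vertices $S,T$ of $\mathcal{FS}(\Gamma;\mathcal A)$ as cliques of $\mathcal G$. Choose $[a]\in S$, $[b]\in T$, and a surgery path $[a]=x_0,\dots,x_M=[b]$. After deleting consecutive repetitions,
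$$\sigma:\quad S,\ \{x_0\},\ \{x_0,x_1\},\ \{x_1\},\ \dots,\ \{x_M\},\ T$$
is a path in $\mathcal{FS}(\Gamma;\mathcal A)$. We check that it is taut.

Let $p$ be a path of length $n$ from $S$ to $T$. Choosing elements of its cliques gives a path from $[a]$ to $[b]$ in $\mathcal G$ of length at most $n+1$. The map $x\mapsto\{x\}$ is 2-Lipschitz. So Corollary 4.4 puts every vertex of $\sigma$ within
$$2\left(\frac{15(n+1)}{4096}+237583\right)+2\ \le\ \varepsilon n+C$$
of $p$. Lemma 5.1(a) applies, and $24C+10<2\cdot10^7$. ∎

Surgery paths are also taut in $\mathcal G$, so the graph of one-edge free splittings is hyperbolic with the same constant.

**Proof of Theorem B.** By Lemma 5.1(b), it suffices to show that the path $\sigma$ above lies in $Y$ when $S,T\in Y$. By (T1), it suffices to show that an element $g$ that is elliptic in $S$ and $T$ is elliptic in every splitting on $\sigma$.

Suppose not. Then $g$ has infinite order. After replacing $g$ by $g^{-1}$ if necessary, Proposition 2.2 gives a cut $x$ with $gx\subsetneq x$, where
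$$x=h\cap H,\qquad h\in\Sigma(S),\qquad H\in\Sigma(T)\cup\{\Omega\}.$$
Choose $\xi\in x\setminus gx$. Then $g^n\xi\in x$ for all $n\ge0$, and $g^n\xi\notin x$ for all $n<0$.

Since $g$ fixes a vertex of $S$, the side of $h$ facing away from that vertex has pairwise disjoint $\langle g\rangle$-translates. So the truth value of "$g^n\xi\in h$" is the same for all $n\in\mathbb Z$, with at most one exception. The same holds for $H$. Hence the truth value of "$g^n\xi\in x$" is the same for all $n$, with at most two exceptions. This is a contradiction. ∎

## 6. Proof of Theorem C

We follow the route of [KR] and [HM2, §6], now with absolute constants. We use the following result.

**Kapovich–Rafi criterion** [KR, Proposition 2.5]. Let $X$ be a connected δ-hyperbolic graph, let $X'$ be a connected graph, and let $\pi$ be a λ-Lipschitz surjection between their vertex sets. Suppose that whenever $d(\pi v,\pi w)\le1$, the image of every geodesic from $v$ to $w$ has diameter at most $D$. Then $X'$ is hyperbolic with a constant depending only on δ, λ and $D$.

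Let $\mathcal A$ be nonexceptional, and write $\mathcal{FF}=\mathcal{FF}(\Gamma;\mathcal A)$. For a free splitting $T$, let $\mathcal E(T)$ be the free factor system formed by its nontrivial vertex stabilizers. Its depth is $2\beta+\nu-1$, where β is the first Betti number of $T/\Gamma$ and ν is the number of nontrivial vertex groups. For a one-edge splitting $a$ the depth is at most $2$. So $\mathcal E(a)\neq\mathcal A$, and $\mathcal E(a)$ is a vertex of $\mathcal{FF}$.

**Lemma 6.1** (cf. [HM2, §6.2]). If $a,a'$ are compatible one-edge splittings, then $d(\mathcal E(a),\mathcal E(a'))\le4$ in $\mathcal{FF}$.

*Proof.* Assume $a\neq a'$, and let $T$ be their two-edge refinement. If $\mathcal E(T)\ne\mathcal A$, it is a vertex within distance one of both systems. Otherwise $\mathcal E(T)$ has depth at least $3$, which leaves two cases.

*The graph $T/\Gamma$ has one vertex and two loops.* Then $\Gamma=V*\langle s\rangle*\langle t\rangle$, and the two systems are $\{[V*\langle s\rangle]\}$ and $\{[V*\langle t\rangle]\}$. Both are within distance two of $\{[V],[\langle s\rangle],[\langle t\rangle]\}$, through $\{[V],[\langle s\rangle]\}$ and $\{[V],[\langle t\rangle]\}$ respectively. Omit $[V]$ if $V$ is trivial.

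*The graph $T/\Gamma$ has two vertices, both with nontrivial group.* Then we can write $\Gamma=V*W*\langle t\rangle$ so that each of the two systems is one of
$$\{[V*\langle t\rangle],[W]\},\qquad\{[V*W]\},\qquad\{[V*tWt^{-1}]\}.$$
The first contains $\{[V],[W],[\langle t\rangle]\}$. The other two contain it once $[\langle t\rangle]$ is added to them. So all three are within distance two of it. ∎

Define $\pi(T)=\mathcal E(T)$ if $\mathcal E(T)\neq\mathcal A$. Otherwise let $\pi(T)=\mathcal E(a)$ for some one-edge collapse $a$ of $T$. In both cases $T$ has a one-edge collapse $a_T$ with $\pi(T)\sqsubset\mathcal E(a_T)$.

By Lemma 6.1, π is 6-Lipschitz. It is surjective, because every free factor system other than $\{[\Gamma]\}$ has the form $\mathcal E(T)$. In particular $\mathcal{FF}$ is connected.

Suppose $d(\pi S,\pi T)\le1$, and let $\mathcal B$ be the smaller of the two systems. Both $a_S$ and $a_T$ lie in the set $Y$ of splittings rel $\mathcal B$. The set $\pi(Y)$ lies within distance one of $\mathcal B$.

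By Theorem A, a geodesic from $S$ to $T$ lies within $2\delta+1$ of a geodesic from $a_S$ to $a_T$. By Theorem B, it therefore lies within $2\delta+1+Q$ of $Y$. Its image under π has diameter at most $12(2\delta+1+Q)+2$. The Kapovich–Rafi criterion now gives an absolute hyperbolicity constant for $\mathcal{FF}$.

Finally, let $n\ge3$. The free factor graph of $F_n$ is the subgraph of $\mathcal{FF}(F_n;\emptyset)$ spanned by the systems with one component. Send each system to one of its components.

Two distinct components $[B],[B']$ of one system are at distance at most $4$ in the free factor graph. To see this, take $B,B'$ in a common free decomposition and choose rank-one free factors $Z\le B$ and $Z'\le B'$. Then $Z*Z'$ is a proper free factor, which gives the path $B,\,Z,\,Z*Z',\,Z',\,B'$.

Our map is therefore a 5-Lipschitz retraction that moves each vertex by at most one. So the two graphs are quasi-isometric with absolute constants. Enlarging $\delta'$ completes the proof. ∎

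## References

[Ao] T. Aougab, *Uniform hyperbolicity of the graphs of curves*, Geom. Topol. 17 (2013).

[BF1] M. Bestvina and M. Feighn, *Hyperbolicity of the complex of free factors*, Adv. Math. 256 (2014).

[BF2] M. Bestvina and M. Feighn, *Subfactor projections*, J. Topol. 7 (2014).

[Bo] B. Bowditch, *Uniform hyperbolicity of the curve graphs*, Pacific J. Math. 269 (2014).

[BH] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[CQR] M. Clay, Y. Qing and K. Rafi, *Uniform fellow traveling between surgery paths in the sphere graph*, Algebr. Geom. Topol. 17 (2017); arXiv:1610.05832.

[CRS] M. Clay, K. Rafi and S. Schleimer, *Uniform hyperbolicity of the curve graph via surgery sequences*, Algebr. Geom. Topol. 14 (2014).

[Du] M. J. Dunwoody, *Accessibility and groups of cohomological dimension one*, Proc. London Math. Soc. 38 (1979).

[HM1] M. Handel and L. Mosher, *The free splitting complex of a free group, I: hyperbolicity*, Geom. Topol. 17 (2013).

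[HM2] M. Handel and L. Mosher, *Relative free splitting and free factor complexes I: Hyperbolicity*, arXiv:1407.3508.

[HM3] M. Handel and L. Mosher, *Relative free splitting and free factor complexes: An overview*, arXiv:2607.19249.

[Ha] A. Hatcher, *Homological stability for automorphism groups of free groups*, Comment. Math. Helv. 70 (1995).

[HPW] S. Hensel, P. Przytycki and R. Webb, *1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs*, J. Eur. Math. Soc. 17 (2015).

[HH] A. Hilion and C. Horbez, *The hyperbolicity of the sphere complex via surgery paths*, J. Reine Angew. Math. 730 (2017).

[Ho] C. Horbez, *Hyperbolic graphs for free products, and the Gromov boundary of the graph of cyclic splittings*, J. Topol. 9 (2016).

[KR] I. Kapovich and K. Rafi, *On hyperbolicity of free splitting and free factor complexes*, Groups Geom. Dyn. 8 (2014).
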